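# Topology forces blow-up for supercritical corotational wave maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bizoń, Chmaj and Tabor conjectured in 1999 that corotational wave maps $\mathbb R^{1+3}\to S^3$ of nonzero degree always develop singularities. We prove this for all smooth finite-energy data, with a lifespan at most a universal constant times the energy. In every dimension $d\ge3$ we also prove that a corotational wave map with $H^\infty$ data either blows up in finite time, or has degree zero and scatters. We assume neither smallness nor an a priori bound.

## 1. Introduction

Let $d\ge 3$. A smooth corotational wave map $\mathbb R^{1+d}\to S^d$ has the form $U=(\frac{x}{|x|}\sin\varphi,\cos\varphi)$, where $\varphi(t,r)$ is smooth, odd in $r$, and solves
$$\varphi_{tt}-\varphi_{rr}-\frac{d-1}{r}\varphi_r+\frac{d-1}{2r^2}\sin2\varphi=0. \tag{1.1}$$
The conserved energy is
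$$E=\frac12\int_0^\infty\Big(\varphi_t^2+\varphi_r^2+(d-1)\frac{\sin^2\varphi}{r^2}\Big)r^{d-1}dr .$$
It is supercritical: $\varphi(\lambda t,\lambda r)$ has energy $\lambda^{2-d}E$. If $E<\infty$, then $\varphi(t,\infty)=k\pi$ for a fixed integer $k$, which we call the degree. For odd $d$ it is the topological degree.

For $d=3$, Bizoń, Chmaj and Tabor [2, §4] wrote: "The nonzero degree data are not small by definition, and we conjecture that they always develop singularities." This expected collapse is also the motivation for Skyrme's modification of the model; see [12].

### Results

**Theorem 1.** *Let $d=3$. There is an absolute constant $C$ such that every smooth finite-energy solution of (1.1) on $[0,T]$ with $k\ne0$ satisfies*
$$T\le CE .$$
*More generally, for every degree $k$ and every $\varepsilon>0$,*
$$\big|\{t\in[0,T]:\|\varphi(t)-k\pi\|_{L^\infty}>\varepsilon\}\big|\le C_\varepsilon E .$$

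Scaling shows that no other power of $E$ is possible.

For the next theorem we use the standard local theory [19]. If $\nabla_{t,x}U(0)\in H^m(\mathbb R^d)$ for all $m$, there is a maximal smooth solution with $\nabla_{t,x}U\in C([0,T_+);H^m)$ for all $m$. If $T_+<\infty$, its gradient is unbounded.

**Theorem 2.** *Let $d\ge3$ and let $U$ be such a solution, with corotational data.*

*(a) If $T_+=\infty$, then $k=0$ and the solution scatters. Precisely, regard $v=\varphi/r$ as a radial function on $\mathbb R^{d+2}$. There is a free wave $v_+$ such that*
$$\|\nabla_{t,x}(v-v_+)(t)\|_{H^m(\mathbb R^{d+2})}\to0\quad\text{as }t\to\infty,\ \text{ for every } m .$$

*(b) If $k\neq0$ and $(\varphi,\varphi_t)(0,r)=(k\pi,0)$ for $r\ge R$, then $T_+\le C_d\,(R+E^{1/(d-2)})$.*

Our argument applies to the more general equation
$$u_{tt}-u_{rr}-\frac{d-1}{r}u_r+\frac{f(u)}{r^2}=0,\qquad f=F', \tag{1.2}$$
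where $F\in C^\infty(\mathbb R)$ satisfies
$$F\ge0,\qquad F(0)=0,\qquad F''(0)>0,\qquad 2F(u)-uf(u)\le C(1+|u|). \tag{H}$$
Equation (1.1) is the case $u=\varphi-k\pi$, $F=\frac{d-1}2\sin^2u$. We call a solution $u\in C^\infty(I\times[0,\infty))$ *regular* if $u(t,\infty)=0$ and
$$E:=\sup_{t\in I}\int_0^\infty\Big(\frac{u_t^2+u_r^2}{2}+\frac{F(u)}{r^2}\Big)r^{d-1}dr<\infty .$$
A smooth solution whose data have finite energy and vanish at infinity is regular, by the energy inequality on cones.

**Theorem 3.** *Assume (H) and $d\geq3$. Let $u$ be regular on $[0,\infty)$, and suppose that for every $j\ge1$*
$$(\partial_t+\partial_r)^j\big(r^{(d-1)/2}u\big)(0,r)\to0\quad\text{as }r\to\infty. \tag{1.3}$$
*Then $\|u(t)\|_{L^\infty}\to0$ as $t\to\infty$.*

For example, the equivariant Yang–Mills equation in space dimension $d+2\ge5$ is
$$w_{tt}-w_{rr}-\frac{d-1}rw_r+\frac d{r^2}w(w^2-1)=0.$$
It has the form (1.2) with $u=w+1$, and (H) holds. Thus, under (1.3), it has no global smooth finite-energy solution with $w(t,0)=1$ and $w(t,\infty)=-1$.

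Our constants come from compactness arguments and are not explicit. We make no claim about the blow-up profile.

### Previous results

Shatah [18] constructed a self-similar blow-up solution for $d=3$. It was found in closed form by Turok and Spergel [23], and in higher dimensions by Bizoń and Biernat [1]. Its stability was proved by Donninger [9] and Costin–Donninger–Xia [6] for $d=3$, by Glogić [14] for all $d\geq 3$, and by Donninger–Moscatelli [10] without symmetry. Ghoul, Ibrahim and Nguyen [13] constructed type II blow-up for $d\ge7$. These results concern data that are locally close to special profiles. To my knowledge, no criterion forcing blow-up for general large data was known.

Small data give global solutions [20]. Special families of large global solutions are studied in [3, 5]. For general large data, Dodson and Lawrie [8] proved scattering for $d=3$ and $k=0$, *assuming* that the critical Sobolev norm stays bounded. Theorem 2(a) shows that this bound holds automatically for global $H^\infty$ solutions, in all dimensions $d\ge3$. In particular, there is no blow-up at infinite time.

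Topological blow-up criteria are known for the harmonic map heat flow [4]. If concentration is prevented, by an obstacle [16] or by the Skyrme term [15], solutions of every degree instead relax to a soliton.

### Method

Our scattering step (Section 6) uses the same reduction as Geba, Nakanishi and Rajeev [12]. They write $u=rv$ and treat $v$ as a radial wave in two more dimensions. The radial Sobolev inequality controls the quantity $rv$, and product estimates then make the nonlinearity perturbative. They use this for small data. For large data, we first consider the outermost radius $\lambda(t)$ at which $|rv|=\varepsilon$.

Suppose this radius is positive at a suitably chosen late time. After rescaling we obtain a nonzero solution that exists for all times, is small for $r\ge1$, and receives no incoming radiation. We show that it has bounded energy on outgoing cones. In the distant past it therefore emits no radiation either, and so converges to a static solution, which must vanish. Since the energy on outgoing cones is nonincreasing, the solution is zero, a contradiction.

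Several ingredients are adapted from elsewhere. The selection of points follows the doubling method [17] and Simon's scaling argument [21]. The weighted identities are of the $r^p$ type of Dafermos and Rodnianski [7]. The principle that non-radiative solutions are static comes from the channel-of-energy method [11, 16]. We prove the versions we need.

## 2. Preliminaries

Put $\kappa=(d-1)/2\ge1$, $\Pi=\mathbb R\times(0,\infty)$, $L=\partial_t+\partial_r$ and $\underline L=\partial_t-\partial_r$. Define
$$\psi=r^\kappa u,\qquad p=L\psi,\qquad q=\underline L\psi,$$
$$G(u)=\tfrac12\kappa(\kappa-1)u^2+F(u),\qquad g=G',\qquad W=r^{2\kappa-2}G(u)\ge0 .$$
Equation (1.2) becomes
$$\underline LL\psi=-S,\qquad S=r^{\kappa-2}g(u)=\frac{g(u)}{u}\,\frac{\psi}{r^2}. \tag{2.1}$$
Define $\nu>0$ by $\nu(\nu+1)=g'(0)$. Since $F''(0)>0$, we have $\nu+1>\kappa$.

Commuting with $L$ and integrating along an incoming ray gives
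$$L^{j+1}\psi(t,r)=L^{j+1}\psi(t-a,r+a)-\int_0^a(L^jS)(t-\sigma,r+\sigma)\,d\sigma . \tag{2.2}$$
Here $L^jS$ is a smooth function of $r>0$ and $\psi,L\psi,\dots,L^j\psi$.

For a regular solution, integration by parts shows that the energy equals $\int_0^\infty(\frac14(p^2+q^2)+W)\,dr$. On the outgoing cone $t-r=s$, set
$$M(s,R)=\int_0^R\big(\tfrac12p^2+W\big)(s+r,r)\,dr,\qquad N(s,R)=\int_0^R r\,p^2(s+r,r)\,dr .$$
The flux $M(s,R)$ equals the energy in $r\le R$ at time $s+R$. So $M\le E$, and clearly $N\le2RM$. Since $\psi(t,0)=0$, Cauchy–Schwarz gives the radial Sobolev bounds
$$\psi^2\le2Er,\qquad \psi(s+r,r)^2\le2rM(s,R)\quad(r\le R). \tag{2.3}$$

From (2.1) one computes
$$\partial_t(\tfrac12p^2+W)=\tfrac14L(p^2-q^2),$$
$$\partial_t(rp^2)+\tfrac12p^2+W=L\big(r(\tfrac12p^2-W)\big)+\kappa r^{2\kappa-2}(2F-uf).$$
Integrating along the cone, we obtain
$$\partial_sM=\tfrac14(p^2-q^2)(s+R,R), \tag{2.4}$$
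$$\partial_sN+M\le\tfrac R2\,p^2(s+R,R)+J(s,R), \tag{2.5}$$
where $J(s,R)=\kappa\int_0^Rr^{2\kappa-2}(2F-uf)(u(s+r,r))\,dr$. By (H) and (2.3),
$$J(s,R)\le CR^{d-2}+CR^{(d-2)/2}M^{1/2}\le\tfrac12M+C'R^{d-2}. \tag{2.6}$$

Below, $w=O(r^a)$ means $|w|\le Cr^a$ on $\mathbb R\times[1,\infty)$. Limits as $r\to\infty$ are uniform in $t$.

## 3. Solutions without incoming radiation

A distributional solution of (2.1) is *$L$-smooth* if $L^j\psi$ is continuous for every $j\ge0$. Formula (2.2) remains valid for such solutions.

**Lemma 4.** *Let $m\ge\kappa$ be an integer, $0<r_1\le R$ and $0<A\le1$. Let $\psi$ be $L$-smooth near*
$$\Gamma=\{|t-t_1|\le r-r_1,\ r\le2R\}.$$
*Suppose $|u|\le A$ on $\Gamma$ and $|L^{m+1}\psi|\le B$ on $\Gamma\cap\{r\ge R\}$. Then for $0\le j\le m+1$,*
$$|L^j\psi(t_1,r_1)|\le C_m\,r_1^{\kappa-j}\big(A+BR^{1/4}r_1^{\,m+3/4-\kappa}\big).$$

*Proof.* Let $Y(\rho)$ be the maximum of $|L^{m+1}\psi|$ on $\Gamma\cap\{r\ge\rho\}$. Fix $(t,\rho)\in\Gamma$ with $\rho\le R$ and put
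$$y(x)=\rho^{-\kappa}\psi(t+\rho(x-1),\rho x),\qquad1\le x\le2 .$$
This outgoing segment lies in $\Gamma$. Hence $|y|\le2^\kappa A$ and $|y^{(m+1)}|\le Z:=\rho^{m+1-\kappa}Y(\rho)$. Interpolation on $[1,2]$ gives
$$|y^{(i)}|\le CA\,(1+Z/A)^{i/(m+1)},\qquad0\le i\le m+1. \tag{3.1}$$

On the segment, $S=\rho^{\kappa-2}x^{\kappa-2}g(x^{-\kappa}y)$, and $g(0)=0$. So the $m$-th derivative of $\rho^{2-\kappa}S$ in $x$ is a sum of bounded multiples of products $y^{(i_1)}\cdots y^{(i_l)}$, with $l\ge1$ and $\sum i_h\le m$. By (3.1), $A\le1$ and Young's inequality, this sum is at most $\frac14Z+CA$ in absolute value. Thus
$$|L^mS(t,\rho)|\le\frac{Y(\rho)}{4\rho}+CA\rho^{\kappa-m-2}.$$

Incoming rays followed backwards to $r=R$ stay in $\Gamma$. So (2.2) yields
$$Y(\rho)\le B+CA\rho^{\kappa-m-1}+\frac14\int_\rho^RY(r)\frac{dr}r .$$
Since $m+1-\kappa\ge1$, Gronwall's inequality gives $Y(\rho)\le B(R/\rho)^{1/4}+2CA\rho^{\kappa-m-1}$. Now apply (3.1) at $(t_1,r_1)$. ∎

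Call an $L$-smooth solution on $\Pi$ *outgoing* if $|u|\le1$ for $r\ge1$ and $L^j\psi=O(r^{\kappa-j})$ for every $j$. Letting $R\to\infty$ in Lemma 4 shows that outgoing solutions satisfy
$$|L^j\psi(t,r)|\le C_j\,r^{\kappa-j}\sup_{t'\in\mathbb R,\ \rho\ge r}\rho^{-\kappa}|\psi(t',\rho)|\qquad(r\ge1), \tag{3.2}$$
where $C_j$ depends only on $j$, $d$ and $F$.

**Lemma 5 (linear Liouville theorem).** *Let $b<a<\nu+1$ with $-\nu\notin[b,a]$. Let $w$ be a real continuous solution on $\Pi$ of*
$$\underline LLw=-\nu(\nu+1)r^{-2}w,\qquad |w|\le C\max(r^a,r^b).$$
*Suppose $L^jw\to0$ as $r\to\infty$ for some $j\ge1$. Suppose also that either $b>0$, or $\underline Lw\to0$ as $r\to\infty$. Then $w=0$.*

*Proof.* Let $K\subset(0,\infty)$ be a compact interval. Let $X$ be the Banach space of bounded continuous functions of $t$ with Fourier support in $K$, and write $D=-i\partial_t$. A smooth multiplier $\chi(D)$ acts on $X$ with norm at most $C\|\chi\|_{C^2(K')}$, where $K'\subset(0,\infty)$ is a slightly larger interval.

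Let $z$ be the convolution of $w$ in time with a Schwartz function whose Fourier support lies in $K$. It solves the $X$-valued ODE $z_{rr}=(\nu(\nu+1)r^{-2}-D^2)z$. Therefore
$$z=h_+(rD)c_++h_-(rD)c_-,\qquad c_\pm\in X .$$
Here $h_\pm(x)$ are the multiples of the Hankel functions $\sqrt x\,H^{(1,2)}_{\nu+1/2}(x)$ with
$$h_\pm(x)=e^{\pm ix}(1+e_\pm(x)),\qquad e_\pm^{(l)}(x)=O(x^{-1-l})\quad(x\to\infty).$$
The representation holds because the Wronskian is a nonzero multiple of $D$, which is invertible on $X$. It follows that
$$L^jz=(2iD)^jc_+(t+r)+O(1/r),\qquad \underline Lz=2iD\,c_-(t-r)+O(1/r).$$

The first formula gives $c_+=0$. If $\underline Lw\to0$, the second gives $c_-=0$. If instead $b>0$, we use that $r^\nu h_-(r\omega)\to\gamma\omega^{-\nu}$ in $C^2(K')$ as $r\to0$, with $\gamma\ne0$. Since $r^\nu z\to0$, again $c_-=0$.

So $z=0$ in all cases. As $w$ is real, its Fourier support in time lies in $\{0\}$. Being bounded in $t$, it is independent of $t$. Hence $w=c_1r^{\nu+1}+c_2r^{-\nu}$, and the growth bound forces $c_1=c_2=0$. ∎

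**Lemma 6.** *Let $b<a$, and suppose $w=O(r^a)$ but $w\ne O(r^b)$. There are points $(t_*,r_*)$, with $r_*$ arbitrarily large and $w(t_*,r_*)\ne0$, such that*
$$\tilde w(t,r)=\frac{w(t_*+r_*t,\,r_*r)}{w(t_*,r_*)}\quad\text{satisfies}\quad|\tilde w|\le2\max(r^a,r^b)\ \text{ for } r\ge1/r_* .$$

*Proof.* For $\delta>0$, the supremum of $|w|/(r^b+\delta r^a)$ over $r\ge1$ is finite, and it tends to infinity as $\delta\to0$. Any point where the ratio exceeds half its supremum gives the stated bound. On bounded ranges of $r$ the ratio is bounded independently of $\delta$, so $r_*\to\infty$ as $\delta\to0$. ∎

**Lemma 7.** *There is $\varepsilon_0\in(0,1]$ such that every outgoing solution with $|u|\le\varepsilon_0$ for $r\ge1$ satisfies*
$$\psi=O(r^{1/4}),\qquad p=O(r^{-3/4}),\qquad W=O(r^{-3/2}),\qquad S=O(r^{-7/4}).$$

*Proof.* The first bound implies the others, by (3.2) and $G(0)=g(0)=0$. Suppose it fails for outgoing solutions $\psi_n$ with $|u_n|\le1/n$ on $r\ge1$. Apply Lemma 6 to $\psi_n$ with $a=\kappa$, $b=1/4$ and $r_*\ge n$. This gives functions $w_n$ with $w_n(0,1)=1$. On $r\ge1/n$ they solve $\underline LLw_n=-V_nw_n/r^2$, where $V_n\to\nu(\nu+1)$ uniformly.

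Estimate (3.2) is invariant under dilations and under multiplication by constants. Hence
$$|L^jw_n|\le2C_j\,r^{-j}\max(r^\kappa,r^{1/4}),\qquad r\ge1/n .$$
Both null derivatives of $Lw_n$ are locally bounded, so a subsequence of $Lw_n$ converges locally uniformly on $\Pi$. Moreover, for $1/n\le\delta\le1$,
$$\Big|w_n(s+r,r)-\int_\delta^rLw_n(s+\rho,\rho)\,d\rho\Big|\le2\delta^{1/4}.$$
So $w_n$ also converges locally uniformly. Its limit satisfies the hypotheses of Lemma 5, with any $j>\kappa$, but equals $1$ at $(0,1)$. This is a contradiction. ∎

**Lemma 8.** *Let $\psi\in C^1(\Pi)$ solve (2.1), with $|\psi|\le Cr^{1/2}$ on $\Pi$ and $\nabla_{t,r}\psi\to0$ as $r\to\infty$. Then $\psi$ is independent of $t$. If also $\int_0^\infty(\psi_r^2+W)\,dr<\infty$, then $\psi=0$.*

*Proof.* Let $w$ be either $\psi$ or a difference $\psi(t+h,r)-\psi(t,r)$. In both cases $\underline LLw=-Vw/r^2$. Since $|u|\le Cr^{1/2-\kappa}$, the potential $V$ is bounded on each region $r\ge r_0>0$ and tends to $\nu(\nu+1)$ as $r\to\infty$. Integrating from infinity along both families of null rays gives
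$$|w_t|,\ |w_r|\le\int_r^\infty\sup_t|Vw(t,\rho)|\,\frac{d\rho}{\rho^2}. \tag{3.3}$$

We claim that
$$w=O(r^a),\quad b<a<1,\quad-\nu\notin[b,a]\quad\Longrightarrow\quad w=O(r^b). \tag{3.4}$$
Otherwise, take the rescalings from Lemma 6 with $r_*\to\infty$. By (3.3), they are locally uniformly Lipschitz, with gradients $O(r^{a-1})$ uniformly. A subsequential limit contradicts Lemma 5.

Applied to $w=\psi$, (3.4) gives $\psi=O(r^{1/2-\nu})$. Then (3.3) gives $\psi_t=O(r^{-1/2-\nu})$. Now let $w$ be a time difference. It is $O(r^{-1/2-\nu})$, and this exponent is below $-\nu$. So (3.4) shows that $w=O(r^{-l})$ for every $l$. Integrating (3.3) in $r$, we find
$$\sup_{r\ge r_0}r^l|w|\le\frac{\sup_{r\ge r_0}|V|}{l(l+1)}\ \sup_{r\ge r_0}r^l|w| .$$
For large $l$ this forces $w=0$ on $r\ge r_0$. Since $r_0$ and $h$ are arbitrary, $\psi$ is static.

Under the last hypothesis, Hardy's inequality shows that $\frac12r^{d-1}u_r^2+r^{d-3}F(u)$ is integrable. The static equation gives
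$$\frac d{dr}\Big(\tfrac12r^du_r^2-r^{d-2}F(u)\Big)=-(d-2)\Big(\tfrac12r^{d-1}u_r^2+r^{d-3}F(u)\Big).$$
By integrability, the bracket on the left tends to zero along suitable sequences $r\to0$ and $r\to\infty$. Hence $u_r=0$, and so $u=0$. ∎

## 4. Rigidity

Let $u_n$ be regular solutions on time intervals that exhaust $\mathbb R$. Assume:

**(i)** There is a constant $C_0$ such that, on each bounded interval of $s$, we have $M_n(s,2)\le C_0$ for large $n$.

**(ii)** $p_n=P_n(t+r)+\tilde p_n$, where $P_n\to0$ in $L^2_{\rm loc}(\mathbb R)$ and $\tilde p_n\to p$ locally uniformly on $\Pi$.

By (i), $\int_0^\delta|p_n(s+r,r)|\,dr\le C\delta^{1/2}$ for $\delta\le2$. So $\psi_n$ converges locally uniformly on $\Pi$ to
$$\psi(s+r,r)=\int_0^rp(s+\rho,\rho)\,d\rho. \tag{4.1}$$
This limit solves (2.1) on $\Pi$. It may be singular at $r=0$.

**Proposition 9.** *If $\psi$ is outgoing and $|u|\le\varepsilon_0$ for $r\ge1$, then $\psi=0$.*

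*Proof.* We pass to subsequences freely, and we use the bounds of Lemma 7 throughout.

*Step 1: the total emitted radiation is finite.* By (2.4), the function
$$s\mapsto M_n(s,2)-\tfrac14\int_0^sp_n^2(\sigma+2,2)\,d\sigma$$
is nonincreasing. By Helly's theorem we may assume $M_n(s,2)\to\mu(s)\in[0,C_0]$ for every $s$. Put
$$\mathcal M(s)=\mu(s)+\int_2^\infty(\tfrac12p^2+W)(s+r,r)\,dr .$$
This quantity includes any energy that concentrates at $r=0$ in the limit. By Fatou's lemma and Lemma 7,
$$\int_0^\infty(\tfrac12p^2+W)(s+r,r)\,dr\le\mathcal M(s)\le C. \tag{4.2}$$
In particular, $|\psi|\le Cr^{1/2}$ on $\Pi$.

By (2.4), $q_n(s+2,2)$ is bounded in $L^2_{\rm loc}(ds)$, so we may assume it converges weakly. Since $Lq_n=-S_n$, there is $Q\in L^2_{\rm loc}(\mathbb R)$ such that, for each $r>0$, $q_n(s+r,r)$ converges weakly in $L^2_{\rm loc}(ds)$ to
$$\underline L\psi(s+r,r)=Q(s)+\int_r^\infty S(s+\rho,\rho)\,d\rho . \tag{4.3}$$
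Integrate (2.4) over $[s_1,s_2]$ at a radius $R>2$. Let $n\to\infty$ and then $R\to\infty$. By weak lower semicontinuity,
$$\mathcal M(s_2)+\frac14\int_{s_1}^{s_2}Q^2\,ds\le\mathcal M(s_1).$$
Thus $\mathcal M$ is nonincreasing and $Q\in L^2(\mathbb R)$.

*Step 2: the solution vanishes in the distant past.* Apply (2.2) with $a=1$, first for $j=0$ and then for $j=1$. This shows that $p$ and $Lp$ are bounded on every strip $\mathbb R\times[r_0,r_1]\subset\Pi$. So is $\underline Lp=-S$.

By (4.1) and (4.2), there are therefore times $s_l\to-\infty$ such that $\psi(t+s_l,r)$ and $p(t+s_l,r)$ converge locally uniformly, to a solution $\psi_*$ and to $L\psi_*$. Since $Q(\cdot+s_l)\to0$ in $L^2_{\rm loc}$, (4.3) gives
$$\underline L\psi_*(s+r,r)=\int_r^\infty S_*(s+\rho,\rho)\,d\rho .$$
Hence $\psi_*\in C^1(\Pi)$ and $\nabla\psi_*=O(r^{-3/4})$. The energy bound in (4.2) and the bound $|\psi|\le Cr^{1/2}$ pass to the limit. By Lemma 8, $\psi_*=0$.

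*Step 3: the energy vanishes in the distant past.* By (2.5),
$$\int_{s_l}^{s_l+1}M_n(s,2)\,ds\le N_n(s_l,2)+\int_{s_l}^{s_l+1}\big(p_n^2(s+2,2)+J_n(s,2)\big)\,ds .$$
By (i) and (2.6), the region $r\le\delta\le1$ contributes at most $C\delta^{1/2}$ to the right side for large $n$, with $C$ independent of $l$. By (ii) and Step 2, the remaining terms tend to zero when we let first $n\to\infty$ and then $l\to\infty$. Thus $\int_{s_l}^{s_l+1}\mu\,ds\to0$.

The exterior part of $\int_{s_l}^{s_l+1}\mathcal M\,ds$ tends to zero by dominated convergence. As $\mathcal M$ is nonnegative and nonincreasing, it vanishes identically. By (4.1) and (4.2), $\psi=0$. ∎

## 5. Proofs of Theorems 1 and 3

**Proposition 10.** *For every $\varepsilon>0$ there is an integer $n\geq1$ with the following property. Let $u$ be regular on $[0,t_0+n]$, with $t_0\ge n$ and $E\le1$. Assume one of the following.*

**(A)** *$|L^j\psi(0,r)|\le1/n$ for $1\le j\le n$ and $r>t_0-n$.*

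**(B)** *$d=3$, $F=\sin^2u$, and $\int_{r>0,\,|r-t_0|\le h}|L\psi(0,r)|^2dr\le h/n$ for all $h>0$.*

*Then $\|u(t_0)\|_{L^\infty}\le\varepsilon$.*

*Proof.* We may assume $\varepsilon\le\varepsilon_0$. Suppose that for each $n$ there is a counterexample $u_n$, with $t_0=t_n$. After passing to a subsequence, the same alternative holds for all of them. Translate time so that $u_n$ is defined on $[-t_n,n]$ and $\|u_n(0)\|_\infty>\varepsilon$.

**Choice of scale.** By (2.3), $|u_n|<\varepsilon$ for $r>R_0:=2/\varepsilon^2$. So the set $\{|u_n|\ge\varepsilon\}$ is compact. It contains a point $(0,r)$ with $r>0$. Let $(\tau_n,\lambda_n)$ maximize $r-n^{-1/2}|t|$ on this set. Then
$$0<\lambda_n\le R_0,\qquad|\tau_n|\le\lambda_n\sqrt n,\qquad|u_n(\tau_n,\lambda_n)|=\varepsilon .$$
By maximality and continuity, $|u_n|\le\varepsilon$ on
$$\Omega_n=\{-t_n\le t\le n,\ \ r\ge\lambda_n+n^{-1/2}|t-\tau_n|\}.$$
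Note that $|t|\le r\sqrt n$ on $\Omega_n$.

Consider the rescaled solutions $u_n(\tau_n+\lambda_nt,\lambda_nr)$, whose time intervals exhaust $\mathbb R$. We will show that a subsequence satisfies (i) and (ii) of Section 4 and has an outgoing limit. That limit has $|u|\le\varepsilon$ for $r\ge1$ and $|u(0,1)|=\varepsilon$, contradicting Proposition 9.

**Case (A), exterior bounds.** On $\{r\ge2,\ t+r>-n\}$ we have
$$|L^j\psi_n|\le1/n+C_jr^{-1/2},\qquad1\le j\le n. \tag{5.1}$$
This follows by induction from (2.2), integrated back to the initial time. Indeed, (2.3) and bounds for $L\psi_n,\dots,L^j\psi_n$ give $|L^jS_n|\le C_jr^{-3/2}$ on this region.

Fix $K$ and $j$, and let $(t,r)\in\Omega_n$ with $r\le K$. Apply Lemma 4 at this point with $m=\max(j,\lceil\kappa\rceil)$, $A=1$ and $R=\sqrt n$. For large $n$ the region $\Gamma$ lies in $\Omega_n\cap\{|t|\le n\}$, and (5.1) gives $BR^{1/4}\le C_mn^{-1/8}$. Hence
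$$|L^j\psi_n|\le C_jr^{\kappa-j}\quad\text{on }\Omega_n\cap\{r\le K\},\qquad n\ge n(j,K), \tag{5.2}$$
with $C_j$ independent of $K$.

**Case (A), interior energy.** Let $\rho=2\lambda_n$ and suppose $(s_0+\rho,\rho)\in\Omega_n$. Put
$$R(s)=\rho+\frac{s_0-s}{4d},\qquad s_1\le s\le s_0,$$
where $s_1$ is defined by $R(s_1)=2R_0$. For large $n$, the points $(s+R(s),R(s))$ lie in $\Omega_n$, and the corresponding cones lie within the interval of existence. By (2.5), (2.6) and (5.2), at these values of $(s,R)$,
$$\partial_sN_n+\tfrac12M_n\le CR^{d-2}. \tag{5.3}$$
Now use $N_n\le2RM_n$, $\partial_RN_n\ge0$ and $R'=-1/(4d)$. This gives
$$\frac d{ds}\Big(R(s)^{-d}N_n(s,R(s))\Big)\le CR(s)^{-2}.$$
At $s_1$ we have $N_n\le4R_0$, since $E\le1$. Integrating, we get $N_n(s_0,\rho)\le C\rho^{d-1}$.

From now on in Case (A), we use rescaled variables. The last bound says that $N_n(s,2)\le C$ for $|s+2|\le\sqrt n$. On bounded intervals of $s$, for large $n$, (5.3) then gives $\int_{s-1}^sM_n(\sigma,2)\,d\sigma\le C$. Also, $\partial_sM_n(s,2)\le C$ by (2.4) and (5.2). Together these prove (i).

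By (i), (2.3) and (5.2), $\psi_n$ is locally bounded on $\Pi$. By (5.2) and induction in (2.2) with $a=2$, so is every $L^j\psi_n$. For $j\geq1$, both null derivatives of $L^j\psi_n$ are then locally bounded. Along a subsequence, these functions converge locally uniformly. So (ii) holds with $P_n=0$, and the limit is outgoing by (5.2).

**Case (B).** Here $\psi=ru$ and $S=\sin(2u)/r$. We start in unscaled variables. Put $P_n(y)=p_n(-t_n,y+t_n)$ for $y>-t_n$, and $P_n(y)=0$ otherwise. Then
$$\int_{-h}^hP_n^2\le h/n\quad\text{for all } h>0. \tag{5.4}$$
By (2.2), $p_n=P_n(t+r)+\tilde p_n$, where
$$\tilde p_n(t,r)=-\int_0^{t+t_n}S_n(t-\sigma,r+\sigma)\,d\sigma .$$
By (2.3), $|\tilde p_n|\le Cr^{-1/2}$. In particular $Y_n:=\sup_{\Omega_n}|\tilde p_n|$ is finite. We show that it is bounded uniformly in $n$.

Let $(t,r)\in\Omega_n$ with $r\le\sqrt n/2$, and let $0\le h\le r$. Since $|t|\le r\sqrt n$, we have $t+h\le n$, and (5.4) gives
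$$\int_{t+r}^{t+3r}|P_n|\le Crn^{-1/4}.$$
On $\Omega_n$ we have $|S_n|\le 1/r$ and $|LS_n|\le Cr^{-2}(|P_n(t+r)|+Y_n+1)$. Subtracting the integrals that define $\tilde p_n$ therefore gives
$$|\tilde p_n(t+h,r+h)-\tilde p_n(t,r)|\le Cn^{-1/4}+C(Y_n+1)\,h/r. \tag{5.5}$$
On the other hand,
$$\Big|\int_0^hp_n(t+\sigma,r+\sigma)\,d\sigma\Big|=|\psi_n(t+h,r+h)-\psi_n(t,r)|\le3r .$$
Taking $h=\theta r$ with $0<\theta\le1$, we conclude that
$$|\tilde p_n(t,r)|\le C/\theta+C\theta(Y_n+1).$$
Points with $r>\sqrt n/2$ are covered by $|\tilde p_n|\le Cr^{-1/2}$. A small fixed $\theta$ now gives $Y_n\le C$.

Pass to rescaled variables, in which $P_n$ becomes $P_n(\tau_n+\lambda_n\,\cdot)$. By (5.4), its squared $L^2(-K,K)$ norm is at most $(\sqrt n+K)/n$, which tends to zero. Since $|\underline L\tilde p_n|\le1/r$, we have
$$|\tilde p_n|\le C\big(1+\log_+(2/r)\big)$$
on bounded subsets of $\Pi$ for large $n$, with $C$ independent of the subset. As $W\le1$, this proves (i).

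Next we prove (ii). Along incoming rays, $\tilde p_n$ is locally uniformly Lipschitz. Along outgoing rays, use
$$\tilde p_n(t,r)=\tilde p_n(t-2,r+2)-\int_0^2S_n(t-\sigma,r+\sigma)\,d\sigma .$$
The first term obeys (5.5). The functions $S_n$ are locally uniformly $\frac12$-Hölder along outgoing rays, because $p_n$ is locally bounded in $L^2$ on those rays. So $\tilde p_n$ is locally equicontinuous up to errors that tend to zero. A subsequence converges locally uniformly, which proves (ii).

It remains to see that the limit is outgoing. For $r\geq1$ and $0\le h\le r$, it satisfies $|p|\le C$ and $|p(t+h,r+h)-p(t,r)|\le Ch/r$. Also, $LS$ is continuous and $O(r^{-2})$. Take an outgoing difference in (2.2) with $j=0$, and let $a\to\infty$. This gives
$$L^2\psi(t,r)=-\int_0^\infty(LS)(t-\sigma,r+\sigma)\,d\sigma .$$
If $L^i\psi$ is continuous and $O(r^{1-i})$ for all $i\le j$, then $L^jS$ is continuous and $O(r^{-1-j})$. By induction, differentiating under the integral, $\psi$ is outgoing. ∎

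**Proof of Theorem 1.** We may assume $E>0$, and rescale to $E=1$. Then $\int_0^\infty|L\psi(0,r)|^2dr\le4$. Let $n$ be given by Proposition 10. By the weak type $(1,1)$ bound for the Hardy–Littlewood maximal function, the set of $t_0$ for which (B) fails has measure at most $Cn$. At every other $t_0\in[n,T-n]$ we have $\|u(t_0)\|_\infty\le\varepsilon$. So the exceptional times have measure at most $(C+2)n$. Undoing the scaling gives the measure estimate.

If $k\ne0$, then $|u(t,0)|=|k|\pi>1$ for every $t$. Taking $\varepsilon=1$ gives $T\le CE$. ∎

**Proof of Theorem 3.** Rescale so that $E\le1$. Given $\varepsilon$, condition (A) holds for all large $t_0$, by (1.3). ∎

**Proof of Theorem 2(b).** Rescale by $R+E^{1/(d-2)}$, so that $R\le1$ and $E\le1$. Take $\varepsilon=1$ and $t_0=n+1$. Condition (A) holds. Since $|u(t,0)|\ge\pi$, the solution cannot exist on $[0,2n+1]$. ∎

## 6. Scattering: proof of Theorem 2(a)

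On $r\ge1$, the functions $\psi/r$, $\psi_r$ and $\psi_t$ at time zero lie in $H^m(dr)$ for every $m$. Together with (2.1), this gives (1.3). By Theorem 3, $\|u(t)\|_\infty\to0$. Since $u(t,0)=-k\pi$, we get $k=0$ and $u=\varphi$. Using also (2.3), we have $u^2\le C/(1+r)$ for all $t\geq0$.

Write $\kappa(2u-\sin2u)=u^3Z(u^2)$, where $Z$ is entire. On $\mathbb R^{1+(d+2)}$,
$$v_{tt}-\Delta v=v^3Z(|x|^2v^2). \tag{6.1}$$
At late times $rv$ is small everywhere, so we can treat the nonlinearity perturbatively, in the spirit of [12].

**Step 1: time derivatives.** The function $w_j=\partial_t^j\psi$ solves
$$\underline LLw_j+\frac{\kappa(\kappa+1)}{r^2}w_j=H_j,\qquad H_j=r^{\kappa-2}\partial_t^j\big(u^3Z(u^2)\big).$$
Put $W_j=\kappa(\kappa+1)w_j^2/(2r^2)$. The energy $\mathcal E_j=\int(\frac12|\nabla_{t,r}w_j|^2+W_j)\,dr$ is bounded on bounded time intervals, by the local theory.

Multiply the equation by $aLw_j$, where $a=r/(1+r)$. This gives
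$$\frac d{dt}\int a\big(\tfrac12(Lw_j)^2+W_j\big)dr+\int\Big(\tfrac12a'(Lw_j)^2+\big(\tfrac{2a}r-a'\big)W_j\Big)dr=\int aH_jLw_j\,dr .$$
We have $a^2/a'=r^2$ and $2a/r-a'\ge1/(1+r)$. So on $I=[t_0,t_1]$,
$$\int_I\!\int\frac{w_j^2}{r^2(1+r)}\,dr\,dt\le C\mathcal E_j(t_0)+C\int_I\!\int r^2H_j^2\,dr\,dt. \tag{6.2}$$

Let $|I|\ge1$ and fix $r$. The Leibniz rule and the Gagliardo–Nirenberg inequalities in $t$ give the product estimate
$$\|u^3Z(u^2)\|_{H^m(I)}\le C_m\|u\|^2_{L^\infty(I)}\|u\|_{H^m(I)},$$
with $C_m$ independent of $I$ and $r$. Therefore
$$\sum_{j\le m}\int_Ir^2H_j^2\,dt\le C_m\|u(\cdot,r)\|_{L^\infty(I)}^4\sum_{j\le m}\int_I\frac{w_j^2}{r^2}\,dt. \tag{6.3}$$
As $t_0\to\infty$, we have $\|u(\cdot,r)\|^4_{L^\infty(I)}\le o(1)/(1+r)$. For $t_0$ large, depending on $m$, we can thus sum (6.2) over $j\le m$ and absorb the last term. Letting $t_1\to\infty$, we obtain
$$\int_0^\infty\!\!\int_0^\infty\frac{w_j^2}{r^2(1+r)}\,dr\,dt<\infty\quad\text{for all }j. \tag{6.4}$$

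Using $u^4\le C(1+r)^{-2}$ in (6.3) now gives $\iint r^2(1+r)H_j^2<\infty$. Since $\mathcal E_j'=\int H_jw_{j+1}\,dr$, Cauchy–Schwarz and (6.4) show that $\sup_{t\geq 0}\mathcal E_j(t)<\infty$ for every $j$.

**Step 2: space derivatives.** By Step 1, $|\partial_t^ju|\le C_jr^{1/2-\kappa}$ for all $j$. We use the Landau–Kolmogorov inequality on the half-line,
$$\|\partial_t^ju(\cdot,r)\|_\infty\le C\|u(\cdot,r)\|_\infty^{1-j/m}\|\partial_t^mu(\cdot,r)\|_\infty^{j/m}. \tag{6.5}$$
With $m$ large, it gives $|u_{tt}|\le C/r$ for $r\le2$.

Fix $\sigma\in(0,1)$. At each time, $\mathcal Lu=-u_{tt}$, where
$$\mathcal L=-\partial_r^2-\frac{d-1}r\partial_r+\frac{f(u)/u}{r^2}.$$
As $t\to\infty$, $f(u)/u$ converges uniformly to $d-1>\sigma(\sigma+d-2)$. So $\mathcal Lr^\sigma\ge c_\sigma r^{\sigma-2}$ for large $t$, with $c_\sigma>0$. The maximum principle on $(0,2)$ gives $|u|\le C_\sigma r^\sigma$ there. On bounded time intervals the same bound holds by smoothness.

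By (6.5) again, $|\partial_t^ju|\le C_{j,\sigma}r^\sigma$ on $r\le2$, for all $j$ and all $\sigma<1$. Hence every $\partial_t^jv(t)$ is bounded in $L^b(|x|<2)$, uniformly in $t$, for all $b<\infty$. By (6.1), so is $\Delta\partial_t^jv(t)$. Interior $W^{2,b}$ estimates, followed by repeated Schauder estimates, bound all derivatives of $v$ on $|x|\le1$, uniformly in time.

On $r\ge1$, use
$$u_{rr}=u_{tt}-\frac{d-1}ru_r+\frac{f(u)}{r^2}.$$
By Step 1, the one-dimensional Sobolev inequality and induction on the number of $r$-derivatives, $u/r$ and all derivatives of $u$ of positive order are uniformly bounded in $L^2(r^{d-1}dr)$ there. Thus
$$\sup_{t\ge0}\|\nabla_{t,x}v(t)\|_{H^m(\mathbb R^{d+2})}<\infty\quad\text{for all }m. \tag{6.6}$$

**Step 3: scattering.** We now have $|v|\le C(1+r)^{-d/2}$. Since $\psi^2dr=v^2r^{d+1}dr$, (6.4) with $j=0$ shows that $v\in L^b([0,\infty)\times\mathbb R^{d+2})$ for all $b\ge4$.

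Put $b_0=2(d+3)/(d+5)$, so that $3b_0\ge4$. The right side of (6.1) then lies in $L^{b_0}_{t,x}$. Let $\mathcal S(t)$ be the free wave group on $\mathbb R^{d+2}$. The dual form of Strichartz's estimate [22] states that
$$\Big\|\int\mathcal S(-t)(0,H(t))\,dt\Big\|_{\dot H^{1/2}\times\dot H^{-1/2}}\le C\|H\|_{L^{b_0}_{t,x}} .$$
So $\mathcal S(-t)(v,v_t)(t)-(v,v_t)(0)$ converges in $\dot H^{1/2}\times\dot H^{-1/2}$ as $t\to\infty$. By (6.6), it is bounded in $\dot H^m\times\dot H^{m-1}$ for every $m\ge1$. By interpolation, it converges in each of these spaces. The limit of $\mathcal S(-t)(v,v_t)(t)$ gives the initial data of $v_+$. ∎
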